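# Stability of the local Szegő condition for arbitrary generalized indefinite strings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eckhardt and Kostenko proved that the absolutely continuous spectra of certain explicitly solvable generalized indefinite strings survive square-integrable perturbations. We replace the solvable model by an arbitrary string. The set on which the logarithm of the spectral density is locally integrable is shown to be invariant under a class of perturbations containing theirs. In particular, for the Camassa–Holm isospectral problem it is invariant under $H^1$ perturbations of any profile. We also characterize this set in terms of transfer matrices, and we determine the absolutely continuous spectrum for periodic and slowly varying backgrounds.

## 1. Introduction

### 1.1 Setting

A generalized indefinite string $S=(L,\omega,\upsilon)$ consists of $L\in(0,\infty]$, a real distribution $\omega\in H^{-1}_{\rm loc}[0,L)$ and a non-negative Borel measure $\upsilon$ on $[0,L)$. Define $W\in L^2_{\rm loc}[0,L)$ by $\omega(h)=-\int Wh'$, and put $V(x)=\upsilon([0,x))$. For $z\in\mathbb C_+$ the equation
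$$-f''=z\omega f+z^2\upsilon f \tag{1.1}$$
has a non-trivial solution $\psi$, unique up to a factor, with $\psi'\in L^2$, $\psi\in L^2(\upsilon)$, and $\psi(L-)=0$ if $L<\infty$. The Weyl function $m(z)=\psi'(0-)/(z\psi(0))$ is a Herglotz function. Up to a point mass at $0$, its representing measure $\mu$ is a spectral measure of $S$ [EK16, Lemmas 4.2, 5.1, Theorem 5.8].

The Camassa–Holm problem on $[0,\infty)$, with real $u\in H^1_{\rm loc}[0,\infty)$, is
$$-g''+\tfrac14g=z\omega g+z^2\upsilon g,\qquad \omega(h)=\int(uh+u'h')\,dx. \tag{1.2}$$
Its Weyl function is defined in the same way from the solution in $H^1\cap L^2(\upsilon)$ [EK21, §7].

To a Herglotz function $m$ we attach three sets:

- $\sigma_{\rm ess}$, the set of non-isolated points of $\operatorname{supp}\mu$;
- $\Sigma_{\rm ac}=\{\lambda:0<\operatorname{Im}m(\lambda+i0)<\infty\}$, the essential support of the absolutely continuous spectrum, always understood modulo null sets;
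- the **Szegő set** $\mathrm{Sz}$, consisting of the real points near which $\log\operatorname{Im}m(\lambda+i0)$ is integrable.

The set $\mathrm{Sz}$ is open and contained in $\Sigma_{\rm ac}$. Every Herglotz function is the Weyl function of a string [EK16, Theorem 6.1], so every open set occurs as a Szegő set.

### 1.2 Previous results

Eckhardt and Kostenko [EK21] determined $\sigma_{\rm ess}$ and $\Sigma_{\rm ac}$ when $L=\infty$ and, for some $c\in\mathbb R$ and $\alpha,\eta>0$, either
$$\int|W-c-\eta x|^2dx+\int d\upsilon<\infty\quad\text{or}\quad\int\Big|W-c-\frac{\eta x}{1+2\sqrt\alpha x}\Big|^2x\,dx+\int x\,d\upsilon<\infty .$$
Their main application concerns (1.2). If $u-1\in H^1$ and $\upsilon$ is finite, then $\sigma_{\rm ess}=\Sigma_{\rm ac}=[1/4,\infty)$, with multiplicity two on the whole line.

With Kukuljan [EKK] they treated two further models, with $\omega=0$ and $d\upsilon=dx$ or $d\upsilon=(1+2\alpha x)^{-2}dx$. In [EK24] they characterized the spectral measures of the two classes with weight $x$. Bessonov and Denisov [BD] characterized the canonical systems with $\int_{\mathbb R}(1+\lambda^2)^{-1}\log\mu'\,d\lambda>-\infty$. Each of these results concerns one fixed spectral set.

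For Schrödinger operators, stability under $L^2$ perturbations is known for free [DK] and periodic [K] backgrounds. For Jacobi matrices it is known for periodic and finite-gap backgrounds [KS, DKS, Y]. Kiselev, Last and Simon [KLS03] conjectured it for general backgrounds. The results of [CK] on general backgrounds need faster decay and hypotheses on the eigenfunctions. Square-summable first differences of Jacobi coefficients are treated in [D, KSh, LL]. Square-integrable higher derivatives of a potential are treated in [MNV], under an additional $L^p$ decay assumption.

### 1.3 New results

Write $F_I$ for the mean of $F$ over an interval $I$. For a string $S$ set
$$D(I)=|I|\Big(\int_I|W-W_I|^2dx+\upsilon(I)\Big),$$
and define a local length scale, in the spirit of Otelbaev's function, by
$$\gamma(x)=\sup\{r>0:\ (x-r,x+r)\subset(0,L),\ D((x-r,x+r))\le1\}.$$
Then $0<\gamma(x)\le x$. Since $D$ is monotone under inclusion, $\gamma$ is $1$-Lipschitz.

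**Theorem 1.** *Let $S$ be any string whose absolutely continuous spectrum is not empty. Let $\tilde S$ be a string of the same length such that*
$$\iint_{|t-x|<\gamma(x)/2}|F(t)-F(x)|^2\,dt\,dx<\infty\qquad\text{for }F=\tilde W-W\text{ and }F=\tilde V-V. \tag{1.3}$$
*Then $\mathrm{Sz}(\tilde S)=\mathrm{Sz}(S)$ and $\sigma_{\rm ess}(\tilde S)=\sigma_{\rm ess}(S)$. In particular, $\mathrm{Sz}(S)\subset\Sigma_{\rm ac}(\tilde S)$. Condition (1.3) holds if, for some $c\in\mathbb R$,*
$$\int\gamma\,|\tilde W-W-c|^2dx+\int\gamma\,\big(\sqrt{d\tilde\upsilon}-\sqrt{d\upsilon}\big)^2<\infty. \tag{1.4}$$

The last integral is taken against the Hellinger measure. For the two constant-coefficient models $\gamma$ is bounded, and $\gamma(x)\le x$ always. So the four string theorems of [EK21, EKK] are special cases of (1.4).

**Theorem 2.** *Let $(u,\upsilon)$ and $(\tilde u,\tilde\upsilon)$ be arbitrary coefficients of (1.2). Suppose that $\tilde u-u\in H^1[0,\infty)$ and that $\tilde\upsilon-\upsilon$ extends to a bounded functional on $H^1[0,\infty)$. Then the two problems have the same Szegő set. If one of them has absolutely continuous spectrum, their essential spectra also agree.*

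By the Sobolev inequality, the condition on the measures holds if $\tilde\upsilon-\upsilon$ belongs to
$$\mathcal M_2=\Big\{\nu:\ \sum_n|\nu|([n,n+1))^2<\infty\Big\}.$$
So Theorem 2 goes beyond [EK21, EK24] even for the background $u=1$, $\upsilon=0$.

Call $(u,\upsilon)$ **uniform** if $\sup_x\big(\|u\|_{H^1(x,x+1)}+\upsilon([x,x+1))\big)<\infty$. Fix $p>0$. For $z\ne0$ let $M_n(z)$ be the matrix that maps the left-continuous vector $(g'/z-u'g,\ g)^T$ at $(n+1)p$ to its value at $np$, for all solutions $g$ of (1.2).

A holomorphic matrix function is called *real* if it is real on the real axis. We write $\|X\|_U=\sup_{z\in U}\|X(z)\|$.

**Theorem 3.** *Let $(u,\upsilon)$ be uniform and $\lambda_0\in\mathbb R\setminus\{0\}$. Then $\lambda_0\in\mathrm{Sz}$ if and only if there are a disc $U$ centred at $\lambda_0$ and uniformly bounded real holomorphic maps $G_n:U\to SL_2(\mathbb C)$ and $R_n:U\to SO_2(\mathbb C)$ with*
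$$\sum_n\|M_n-G_nR_nG_{n+1}^{-1}\|_U^2<\infty. \tag{1.5}$$

The same characterization holds for every string with absolutely continuous spectrum, with the matrices $M_n$ constructed in Section 5.

Let $\Delta_pu=u(\cdot+p)-u$, and define $\Delta_p\upsilon$ likewise.

**Theorem 4.** *Let $(u,\upsilon)$ be uniform, with $\Delta_p^ku\in H^1[0,\infty)$ and $\Delta_p^k\upsilon\in\mathcal M_2$ for some $k\ge1$. Put $\tau(\lambda)=\limsup_n|\operatorname{tr}M_n(\lambda)|$ for $\lambda\neq0$. Then*
$$\{\tau<2\}\subset\mathrm{Sz}\subset\Sigma_{\rm ac}\subset\{\tau\le2\}.$$

**Corollary 5.** *Let $u-u_0\in H^1[0,\infty)$ and $\upsilon-\upsilon_0\in\mathcal M_2$.*

*(a) If $(u_0,\upsilon_0)$ is $p$-periodic with monodromy matrix $M_{\rm per}$, then $\Sigma_{\rm ac}=\{|\operatorname{tr}M_{\rm per}|\le2\}$.*

*(b) If $d\upsilon_0=v_0\,dx$, the functions $u_0$ and $v_0\ge0$ are bounded, and $u_0^{(k)},v_0^{(k)}\in L^2$ for some $k\ge1$, then*
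$$\Sigma_{\rm ac}=\Big\{\lambda:\ \liminf_{x\to\infty}\big(\lambda u_0(x)+\lambda^2v_0(x)\big)\ge\tfrac14\Big\}.$$
*If moreover $u_0\to1$ and $v_0\to0$, then $\sigma_{\rm ess}=\Sigma_{\rm ac}=[1/4,\infty)$.*

For example, $\Sigma_{\rm ac}=[1/4,\infty)$ for $u\in2+\sin((1+x)^{0.9})+H^1$ and $\upsilon=\sum_{n\ge1}n^{-2/3}\delta_n$.

For uniform coefficients these results transfer to the whole line, with multiplicities (Section 6). The exponent $2$ cannot be increased (Section 8). The method also gives the following.

**Corollary 6.** *Let $q,\tilde q$ be real with $\sup_n\int_n^{n+1}|q|<\infty$ and $\sum_n(\int_n^{n+1}|\tilde q-q|)^2<\infty$. Then the half-line Dirichlet operators $-d^2/dx^2+q$ and $-d^2/dx^2+\tilde q$ have the same Szegő set.*

This proves the Kiselev–Last–Simon conjecture on the Szegő set of any such background. We make no claim about $\Sigma_{\rm ac}\setminus\mathrm{Sz}$. Our results are local in $\lambda$, so they do not reproduce the band-edge and eigenvalue information that [EK24] gives for its two models.

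**Method.** No trace formula is used. We consider a local average $E$ of the logarithm of the inverse transmission coefficient. It is non-negative, and we show that its second variation is bounded on $\ell^2$ at every background. Hence
$$E(\text{background}+X)+E(\text{background}-X)\le2E(\text{background})+C\|X\|^2 .$$
The first variation, which one cannot compute for a general background, cancels. Credit for the known ingredients is given where they are used.

## 2. Chains of transfer matrices

For $v\in\mathbb C^2$ put $[v]=\operatorname{Im}(v_1\bar v_2)$. This form is preserved by $SL_2(\mathbb R)$. We write $M(w)$ for the Möbius action of a matrix on a point $w$. Let $\Omega$ be $\mathbb C$ or $\mathbb C\setminus\{0\}$. Positive constants $c,C$ may change from line to line.

A **chain** is a sequence of real holomorphic maps $M_n:\Omega\to SL_2(\mathbb C)$ such that, on each compact subset of $\Omega$ and uniformly in $n$,
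$$\|M_n(z)\|\le C,\qquad [M_n(z)v]\ge[v]+c\,(\operatorname{Im}z)|v|^2\quad\text{if }\operatorname{Im}z\ge0. \tag{2.1}$$
This is a non-stationary version of the monotonic cocycles of [AK]. Put $M_{n,N}=M_n\cdots M_{N-1}$.

The Weyl functions of a chain are Herglotz functions $m_n$ with $m_n=M_n(m_{n+1})$. The spectral sets of the chain are those of $m=m_0$.

Fix $z\in\mathbb C_+$. If $[v]\ge0$, then $|M_nv|^2\le C[M_nv]$. So all $M_n(z)$ map the closed upper half-plane into one compact subset of $\mathbb C_+$, which therefore contains every $m_n(z)$. By the Schwarz–Pick lemma these maps are uniform strict contractions of the hyperbolic metric. Thus
$$M_{0,N}(z)(w)\to m(z)\qquad(N\to\infty,\ \operatorname{Im}w\ge0). \tag{2.2}$$

The first lemma is a version of an estimate of Last and Simon [LS]. Using the boundary values of $m$, put
$$\rho(\lambda)=\frac{(\operatorname{Im}m)^2}{\pi(1+\lambda^2)|m+i|^4}.$$

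**Lemma 2.1.** *Let $T:\Omega\to SL_2(\mathbb C)$ be real and holomorphic, with $[T(z)v]\ge[v]$ for $z\in\mathbb C_+$. If $m=T(m_*)$ for a holomorphic $m_*:\mathbb C_+\to\mathbb C_+$, then*
$$\int\|T(\lambda)\|^2\rho(\lambda)\,d\lambda\le\frac{1+|m_*(i)|^2}{\operatorname{Im}m_*(i)}.$$

*Proof.* Let $\psi=T^{-1}(m,1)^T$, $\chi=T^{-1}(-i,1)^T$ and $\ell=-\chi_1/\chi_2$. On $\mathbb C_+$ we have
$$\psi_1/\psi_2=m_*,\qquad |\chi_2|^2\operatorname{Im}\ell=-[\chi]\ge1,\qquad \psi_2\chi_2(m_*+\ell)=\det(\psi,\chi)=m+i.$$
The function $F=-(m_*+\ell)^{-1}+(m_*^{-1}+\ell^{-1})^{-1}$ is Herglotz and satisfies
$$|F|\le\frac{1+|m_*|^2}{\operatorname{Im}m_*},\qquad \operatorname{Im}F\ge\frac{(1+|m_*|^2)\operatorname{Im}\ell}{|m_*+\ell|^2}\ge\frac{|\psi|^2}{|m+i|^2}.$$
On the real axis, $|\psi|$ is the Hilbert–Schmidt norm of $T^{-1}\begin{pmatrix}\operatorname{Im}m&\operatorname{Re}m\\0&1\end{pmatrix}$. Hence $\|T\|=\|T^{-1}\|\le|\psi|\,|m+i|/\operatorname{Im}m$ on $\Sigma_{\rm ac}$. Now use $\pi^{-1}\int\operatorname{Im}F(\lambda+i0)(1+\lambda^2)^{-1}d\lambda\le\operatorname{Im}F(i)$. ∎

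For a chain, Lemma 2.1 and the Cauchy–Schwarz inequality give
$$\sup_N\int\|M_{0,N}\|^2\rho\,d\lambda<\infty,\qquad\sup_{n<N}\int\|M_{n,N}\|\rho\,d\lambda<\infty. \tag{2.3}$$

**Lemma 2.2.** *A real point $\lambda_0\in\Omega$ lies in the Szegő set of a chain if and only if*
$$\sup_N\int_J\log\|M_{0,N}(\lambda)\|\,d\lambda<\infty\quad\text{for some open interval }J\ni\lambda_0. \tag{2.4}$$

*Proof.* The function $\log|m+i|$ is non-negative and harmonic, so its boundary values are locally integrable. If $\lambda_0\in\mathrm{Sz}$, then $\log\rho$ is therefore integrable near $\lambda_0$. Now (2.4) follows from (2.3) and $2\log\|M_{0,N}\|\le\rho\|M_{0,N}\|^2-\log\rho$.

The converse is the semicontinuity argument of [DK, KS]. The Herglotz function $M_{0,N}(z)(i)$ is analytic across $J\subset\Omega$, where its imaginary part satisfies $w_N\ge\|M_{0,N}\|^{-2}$. By (2.2), $w_Nd\lambda\to\pi\,d\mu$ vaguely on $J$. Let $k_\varepsilon$ be the tent-shaped approximate identity, and let $J'\Subset J$. Since $\log^-=\max(-\log,0)$ is convex,
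$$\int_{J'}\log^-(k_\varepsilon*w_N)\le\int_J\log^-w_N\le C$$
for small $\varepsilon$. Let $N\to\infty$ and then $\varepsilon\to0$. Fatou's lemma gives $\int_{J'}\log^-\operatorname{Im}m\le C$. The positive part of the logarithm is always locally integrable. ∎

The next lemma is an oscillation-theoretic form of Weyl's theorem.

**Lemma 2.3.** *If two chains satisfy $\tilde M_n-M_n\to0$ locally uniformly, their essential spectra agree in $\Omega$.*

*Proof.* Write real points as $w=\tan\theta$. For $\lambda\in[a,b]\subset\Omega$, lift $M_n(\lambda)$, continuously in $\lambda$, to increasing homeomorphisms $h_n^\lambda$ of $\mathbb R$ commuting with $\theta\mapsto\theta+\pi$. Taking $v$ real in (2.1) and letting $\operatorname{Im}z\to0$ gives $\partial_\lambda h_n^\lambda\ge c$. Put
$$H_N^\lambda=h_0^\lambda\circ\dots\circ h_{N-1}^\lambda,\qquad\Theta_N(a,b)=H_N^b(0)-H_N^a(0).$$
Replacing the argument $0$ by any $\theta$ changes $\Theta_N$ by at most $\pi$. Omitting finitely many initial factors changes it by a bounded amount.

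Suppose $[a,b]\cap\sigma_{\rm ess}=\emptyset$. Then all $m_N$ are real and meromorphic near $[a,b]$. They have non-decreasing lifts $\theta_N$ with $\theta_0(\lambda)=H_N^\lambda(\theta_N(\lambda))$. Hence
$$H_N^b(\theta_N(a))-H_N^a(\theta_N(a))\le\theta_0(b)-\theta_0(a),$$
so $\Theta_N(a,b)$ is bounded. Conversely, if $\Theta_N(a,b)$ is bounded, the real meromorphic Herglotz functions $M_{0,N}(z)(0)$ have boundedly many poles in $[a,b]$. Then $(a,b)\cap\sigma_{\rm ess}=\emptyset$ by (2.2).

For small $\varepsilon>0$ and large $n$, nearby lifts satisfy $h_n^a\le\tilde h_n^{a+\varepsilon}\le\tilde h_n^{b-\varepsilon}\le h_n^b$. So boundedness of $\Theta_N(a,b)$ implies boundedness of $\tilde\Theta_N(a+\varepsilon,b-\varepsilon)$. The argument is symmetric in the two chains. ∎

## 3. The second variation

Fix a chain, a real $\lambda_0$, and an open disc $U\Subset\Omega$ centred at $\lambda_0$. Let $B\Subset U$ be a concentric disc of radius $r$, and put
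$$J=[\lambda_0-r,\lambda_0+r],\qquad\varphi(z)=(r^2-(z-\lambda_0)^2)^6,\qquad y=\operatorname{Im}z.$$
Then $|\varphi|=(2r|y|)^6$ on $\partial B$. The use of such a weight to move an integral off the real axis comes from Killip [K].

The vectors $e_\pm=(\pm i,1)^T/\sqrt2$ are orthonormal, and $[e_++se_-]=(1-|s|^2)/2$. Let $X_n$ be real holomorphic traceless matrix functions on $U$, and set $\varepsilon_n=\|X_n\|_U$. Define
$$M_n^t=M_ne^{tX_n},\qquad A_N(t,z)=e_+^*M_0^t\cdots M_{N-1}^te_+,\qquad E_N(t)=\int_J\varphi\log|A_N(t,\lambda)|\,d\lambda.$$
In the basis $e_\pm$, the group $SL_2(\mathbb R)$ becomes $SU(1,1)$. So for real $t$ and $\lambda$,
$$1\le|A_N|\le\|M_0^t\cdots M_{N-1}^t\|\le2|A_N|. \tag{3.1}$$
In particular $E_N\ge0$.

**Proposition 3.1.** *There are $\delta,C>0$, independent of $N$ and $(X_n)$, such that $|E_N''(t)|\le C\|\varepsilon\|_{\ell^2}^2$ whenever $\|\varepsilon\|_{\ell^2}\le\delta$ and $-2\le t\le2$.*

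*Proof.* The function $[M_n^tv]-[M_nv]$ vanishes for real $z$. By Cauchy's estimates its $y$-derivative is $O(\varepsilon_n|v|^2)$ on $\bar B$. So for small $\delta$ the matrices $M_n^t$ satisfy (2.1) on $\bar B$ with uniform constants.

Fix $z\in\bar B$ with $y>0$. For $|s|\le1$ write
$$M_n^t(e_++se_-)=p_n(s)\,\big(e_++f_n(s)e_-\big).$$
Here $p_n$ is affine and $f_n$ is a Möbius map with $f_n'=p_n^{-2}$. By (2.1),
$$|p_n|^2(1-|f_n|^2)\ge1-|s|^2+cy.$$
Thus $|f_n|<1$. Since $M_n^t$ and its inverse are bounded, $C^{-1}\le|p_n|\le C$. It follows that, for $|s|<1$,
$$1-|f_n(s)|^2\ge cy,\qquad|f_n'(s)|\le\frac1{1+cy}\,\frac{1-|f_n(s)|^2}{1-|s|^2}. \tag{3.2}$$
Moreover, $\partial_s^i\partial_t^jf_n$ and $\partial_s^i\partial_t^j\log p_n$ are $O(\varepsilon_n^j)$ for $1\le i+j\le2$.

Put $s_N=0$ and $s_n=f_n(s_{n+1})$. Then $A_N=\prod_{n<N}p_n(s_{n+1})$. The second bound in (3.2) telescopes, and with the first it gives
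$$\Big|\prod_{j=n}^{l-1}f_j'(s_{j+1})\Big|\le Cy^{-1}(1+cy)^{-(l-n)}.$$
By Young's inequality, the solution of $x_n=f_n'(s_{n+1})x_{n+1}+b_n$, $x_N=0$, therefore satisfies
$$\|x\|_{\ell^q}\le Cy^{-2}\|b\|_{\ell^q}\qquad(q=1,2).$$
Denote $t$-derivatives by dots. Then
$$\dot s_n=f_n'(s_{n+1})\dot s_{n+1}+O(\varepsilon_n),\qquad\ddot s_n=f_n'(s_{n+1})\ddot s_{n+1}+O(\varepsilon_n^2+|\dot s_{n+1}|^2).$$
Hence $\|\dot s\|_{\ell^2}\le Cy^{-2}\|\varepsilon\|_{\ell^2}$ and $\|\ddot s\|_{\ell^1}\le Cy^{-6}\|\varepsilon\|_{\ell^2}^2$. Consequently
$$|\partial_t^2\log A_N|\le C\sum_{n<N}\big(\varepsilon_n^2+|\dot s_{n+1}|^2+|\ddot s_{n+1}|\big)\le Cy^{-6}\|\varepsilon\|_{\ell^2}^2 .$$

The function $A_N$ has no zeros in the closed upper half of $B$, so $\partial_t^2\log A_N$ is holomorphic there. In
$$E_N''(t)=\operatorname{Re}\int_J\varphi\,\partial_t^2\log A_N\,d\lambda$$
replace $J$ by the upper semicircle. There $|\varphi|y^{-6}$ is constant, which proves the bound. ∎

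**Theorem 3.2.** *Let $(M_n)$ be a chain, and let $\tilde M_n:U\to SL_2(\mathbb C)$ be real and holomorphic with $\sum_n\|\tilde M_n-M_n\|_U^2<\infty$. Then (2.4) holds for $(M_n)$ if and only if it holds for $(\tilde M_n)$.*

*Proof.* Condition (2.4) is unaffected by dropping finitely many initial factors. We may therefore assume that $X_n=\log(M_n^{-1}\tilde M_n)$ is defined by its power series and that $\|\varepsilon\|_{\ell^2}\le\delta$. Each $X_n$ is real and traceless. Proposition 3.1 gives
$$E_N(1)+E_N(-1)\le2E_N(0)+C,\qquad E_N(0)+E_N(2)\le2E_N(1)+C.$$
Since $E_N\ge0$, the sequence $E_N(0)$ is bounded exactly when $E_N(1)$ is. The radius $r$ may be taken as small as we wish, and $\varphi(\lambda_0)>0$. So (3.1) finishes the proof. ∎

*Proof of Corollary 6.* For solutions of $-g''+qg=zg$ put $\eta=(g',g)^T$, and define $M_n$ by $\eta(n)=M_n\eta(n+1)$. Then
$$[\eta(n)]-[\eta(n+1)]=\operatorname{Im}z\int_n^{n+1}|g|^2.$$
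On $[n,n+1]$ the equation gives $\|g'\|_\infty\le C\|g\|_\infty$, and hence $\|\eta\|_\infty\le C\|g\|_{L^2}$. So both potentials define chains. By Gronwall's inequality, $\|\tilde M_n-M_n\|_U\le C\int_n^{n+1}|\tilde q-q|$. Apply Theorem 3.2 and Lemma 2.2. ∎

## 4. Characterization of the Szegő set

**Theorem 4.1.** *For any chain, a real $\lambda_0\in\Omega$ lies in $\mathrm{Sz}$ if and only if (1.5) holds for some $U,G_n,R_n$ as in Theorem 3.*

*Proof.* If (1.5) holds, the products of the matrices $\tilde M_n=G_nR_nG_{n+1}^{-1}$ telescope and are bounded on $U\cap\mathbb R$. Theorem 3.2 and Lemma 2.2 give $\lambda_0\in\mathrm{Sz}$.

Conversely, let $\lambda_0\in\mathrm{Sz}$. Choose $r$ in Section 3 so small that $\sup_NE_N(0)<\infty$.

*Step 1: the first variation is square summable.* We argue as in Glaeser's inequality for non-negative functions. From $0\le E_N(\pm1)\le E_N(0)\pm E_N'(0)+C$ we get
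$$|E_N'(0)|\le C\qquad\text{whenever }\|\varepsilon\|_{\ell^2}\le\delta. \tag{4.1}$$
For $n\le N$ and $z\in\bar B$ with $y\ge0$, put
$$\Pi_n=\frac{M_{n,N}\,e_+e_+^*\,M_{0,n}}{A_N(0,z)},\qquad Z_n=i(2\Pi_n-I).$$
The matrix $\Pi_n$ is a projection whose range is spanned by $e_++s_ne_-$. Its kernel is spanned by $M_{0,n}^{-1}e_-$. Since $[M_{0,n}^{-1}e_-]<0$, this vector is a multiple of $\sigma e_++e_-$ with $|\sigma|<1$. So $\|\Pi_n\|\le2/(1-|s_n|)\le C/y$ by (3.2). Also
$$\operatorname{tr}Z_n=0,\qquad\det Z_n=1,\qquad Z_nM_n=M_nZ_{n+1}. \tag{4.2}$$
With imaginary parts taken entrywise, differentiation of $A_N$ gives
$$E_N'(0)=\frac12\sum_{n<N}\int_J\varphi\operatorname{tr}(X_n\operatorname{Im}Z_{n+1})\,d\lambda .$$
Let $\beta_n$ be the norm of the map $h\mapsto\int_J\varphi h\operatorname{Im}Z_n\,d\lambda$ on $H^\infty(U)$. Every $h$ is of the form $h_1+ih_2$ with real $h_j$ of no larger norm, and $\operatorname{Im}Z_n$ is traceless. So (4.1) and duality give $\sum_{n=1}^N\beta_n^2\le C$, uniformly in $N$.

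*Step 2: removing the jump.* Extend $Z_n$ to the lower half of $\bar B$ by $Z_n(\bar z)=\overline{Z_n(z)}$. Cauchy's formula gives $\varphi Z_n=Y_n+Q_n$ on $B\setminus J$, where
$$Y_n(z)=\frac1{2\pi i}\oint_{\partial B}\frac{\varphi Z_n}{\zeta-z}\,d\zeta,\qquad Q_n(z)=\frac1\pi\int_J\frac{\varphi\operatorname{Im}Z_n}{\lambda-z}\,d\lambda.$$
The $Y_n$ are real, traceless and locally uniformly bounded on $B$. The $Q_n$ are locally uniformly bounded on $\mathbb C\setminus J$. To see this, write $2i\operatorname{Im}Z_n$ as the difference of the two boundary values and deform $J$ into two flat circular arcs with the same endpoints. On such arcs $\varphi Z_n$ is uniformly bounded. Outside $\bar U$ we also have $\|Q_n(z)\|\le\beta_n/\operatorname{dist}(z,U)$.

The difference quotient $\mathcal D_n(\lambda,z)=(M_n(\lambda)-M_n(z))/(\lambda-z)$ is uniformly bounded on $U\times B$. By (4.2),
$$Y_nM_n-M_nY_{n+1}=\frac1\pi\int_J\varphi\,\big((\operatorname{Im}Z_n)\mathcal D_n-\mathcal D_n\operatorname{Im}Z_{n+1}\big)\,d\lambda .$$
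Therefore
$$\|Y_nM_n-M_nY_{n+1}\|_B\le C(\beta_n+\beta_{n+1}). \tag{4.3}$$

All these objects depend on $N$, but the bounds do not. Let $N\to\infty$ along a diagonal subsequence. We obtain $Y_n$ and $Q_n$ for all $n$, and a sequence $\beta\in\ell^2$. They satisfy the same bounds, together with $\det(Y_n+Q_n)=\varphi^2$ on $B\setminus J$.

By Vitali's theorem, $Q_n\to0$ on $\mathbb C\setminus J$ as $n\to\infty$. A second application gives $\det Y_n\to\varphi^2$ locally uniformly on $B$.

*Step 3: conjugation.* Work on a smaller disc and with large $n$. Below, $\ell^2$ refers to supremum norms on this disc. By (4.3), $\det Y_n-\det Y_{n+1}\in\ell^2$. So the bounded real traceless matrices $K_n=Y_n/\sqrt{\det Y_n}$ satisfy
$$K_n^2=-I,\qquad K_nM_n-M_nK_{n+1}\in\ell^2 .$$
Let $(a_n,c_n)^T$ be the first column of $K_n$. At $\lambda_0$ the product of the off-diagonal entries is $-1-a_n^2$, so $|c_n(\lambda_0)|$ is bounded below. Its sign is invariant under conjugation by $SL_2(\mathbb R)$, and so is constant for large $n$. After changing the sign of all $K_n$ if necessary and shrinking the disc, $\operatorname{Re}c_n$ is bounded below by a positive constant. Put
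$$G_n=c_n^{-1/2}\begin{pmatrix}1&a_n\\0&c_n\end{pmatrix},\qquad\mathcal J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad P_n=G_n^{-1}M_nG_{n+1}.$$
Then $K_nG_n=G_n\mathcal J$, so $\mathcal JP_n-P_n\mathcal J\in\ell^2$. The matrix $P_n'=(P_n-\mathcal JP_n\mathcal J)/2$ commutes with $\mathcal J$, and $P_n'-P_n\in\ell^2$. Hence $R_n=P_n'/\sqrt{\det P_n'}$ lies in $SO_2(\mathbb C)$ and $R_n-P_n\in\ell^2$. For the finitely many remaining $n$ take $G_n=R_n=I$. ∎

## 5. Arbitrary strings: proof of Theorem 1

### 5.1 Cells

For a solution $f$ of (1.1), the vector $\eta=(f'/z+Wf,\ f)^T$ has a left-continuous version. It satisfies [EK21, §4]
$$d\eta=z\mathcal J\,dH\,\eta,\qquad dH=\begin{pmatrix}dx&-W\,dx\\-W\,dx&W^2dx+d\upsilon\end{pmatrix}.$$
A *cell* $I$ is an interval with endpoints $x<x'$, together with prescribed portions of the atoms of $\upsilon$ at $x$ and $x'$. These portions are counted in $D(I)$. Let $T_I$ be the transfer matrix from the right end of $I$ to the left end. An atom of mass $s$ contributes the factor $\begin{pmatrix}1&zs\\0&1\end{pmatrix}$, so it can be shared between adjacent cells.

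For the solution with value $v$ at the right end,
$$[T_Iv]-[v]=\operatorname{Im}z\int_I\eta^*dH\,\eta. \tag{5.1}$$
For the Weyl solution, $\eta_1/\eta_2$ at either end of a cell is the Weyl function of the remaining string. It is therefore a Herglotz function.

Let $l=|I|$ and
$$g_I=\begin{pmatrix}1&W_I\\0&1\end{pmatrix}\begin{pmatrix}l^{-1/2}&0\\0&l^{1/2}\end{pmatrix}.$$
A substitution shows that $\hat T_I=g_I^{-1}T_Ig_I$ is the transfer matrix of a unit cell. Its coefficients are $\hat W(s)=l\,(W(x+ls)-W_I)$ and the rescaled measure, multiplied by $l$. The total mass of $d\hat H$ on this unit cell is $\operatorname{diag}(1,D(I))$.

**Lemma 5.1.** *The matrices $\hat T_I$ satisfy (2.1), uniformly over all cells with $C^{-1}\le D(I)\le C$.*

*Proof.* Put $d=1+D(I)$. Gronwall's inequality gives $\|\hat T_I\|\le e^{|z|d}$. Let $\|\eta\|_H^2=\int\eta^*d\hat H\,\eta$. By the Cauchy–Schwarz inequality, $\sup|\eta-v|\le|z|d^{1/2}\|\eta\|_H$. Hence
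$$\min(1,D(I))^{1/2}|v|\le\|v\|_H\le(1+|z|d)\|\eta\|_H.$$
Now use (5.1). ∎

For $I=[x,x')$ put $\hat V(s)=l\,(V(x+ls)-V(x))$. Replacing $\eta_1$ by $\eta_1+z\hat V\eta_2$ turns the unit-cell system into
$$\eta'=z\begin{pmatrix}q&-q^2\\1&-q\end{pmatrix}\eta,\qquad q=\hat W+z\hat V.$$
By Gronwall's inequality, $\hat T_I$ is thus a function of the *rescaled data*
$$(\hat W,\hat V,\hat V(1))\in L^2(0,1)\times L^2(0,1)\times\mathbb R$$
that is Lipschitz on bounded sets, locally uniformly in $z$. The same is true of $D(I)=\|\hat W\|_{L^2}^2+\hat V(1)$.

### 5.2 Absolutely continuous spectrum forces a regular partition

The quantity $D$ of a cell starts from $0$ and increases as its right endpoint moves to the right. It jumps only at atoms of $\upsilon$. By sharing atoms we can therefore choose consecutive cells $I_n$, with endpoints $0=x_0<x_1<\cdots$, such that $D(I_n)=1$.

This process does not stop. If it did and $L=\infty$, then $W$ would be constant and $\upsilon$ zero on a half-line. If it did and $L<\infty$, then $W\in L^2(0,L)$ and $\upsilon$ would be finite. In both cases $m$ would be a ratio of real entire functions, contrary to the assumption on $S$. Also $x_n\to L$, since otherwise $D(I_n)\to0$.

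Write $l_n=|I_n|$, $g_n=g_{I_n}$ and $P_n=T_{I_0}\cdots T_{I_{n-1}}g_n$. Then $m=P_n(m_*)$, where $m_*$ is the image of a Herglotz function under $\hat T_{I_n}$. By Lemma 5.1, $m_*(i)$ lies in a compact subset of $\mathbb C_+$ independent of $n$. Lemma 2.1 gives $\int\|P_n\|^2\rho\le C$.

Since $P_{n+1}=P_n\hat T_{I_n}g_n^{-1}g_{n+1}$, for $\lambda$ in a bounded set we have
$$\|g_n^{-1}g_{n+1}\|\le C\|P_n(\lambda)\|\,\|P_{n+1}(\lambda)\|.$$
Integrate this against $\rho$ over a bounded set on which $\int\rho>0$. It follows that the matrices
$$g_n^{-1}g_{n+1}=\begin{pmatrix}\sqrt{l_n/l_{n+1}}&\sqrt{l_nl_{n+1}}\,(W_{I_{n+1}}-W_{I_n})\\0&\sqrt{l_{n+1}/l_n}\end{pmatrix} \tag{5.2}$$
are bounded. Thus $l_{n+1}\asymp l_n$ and $|W_{I_{n+1}}-W_{I_n}|\le C/l_n$.

Put $I_n^*=(x_{n-1},x_{n+2})$. The last bounds give $D(I_n^*)\le C$. For $I\subset I_n^*$ we have $D(I)\le(|I|/|I_n^*|)D(I_n^*)$. Hence $\gamma\ge cl_n$ on $I_n$ for $n\ge1$, and so $\gamma\ge cl_n$ on $I_n^*$ for $n\ge2$.

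### 5.3 Comparison of the two strings

Let $F_1=\tilde W-W$, $F_2=\tilde V-V$ and
$$a_n^2=l_n\sum_{j=1,2}\int_{I_n^*}|F_j-(F_j)_{I_n^*}|^2dx.$$
Up to a bounded factor, $a_n^2$ equals $\sum_j\iint_{I_n^*\times I_n^*}|F_j(t)-F_j(x)|^2$.

For $n\ge2$ divide $I_n^*$ into a fixed number of equal pieces, so short that $|t-x|<\gamma(x)/2$ whenever $t,x$ lie in equal or adjacent pieces. Telescope $F_j(t)-F_j(x)$ through the intermediate pieces and average over the intermediate points. This bounds $a_n^2$ by a constant times the part of the integrals (1.3) with $x\in I_n^*$. Hence $\sum a_n^2<\infty$.

For $n\ge1$ choose $\xi_n\in(x_{2n},x_{2n+1})$ at which $|F_2-(F_2)_{I_{2n}}|^2$ does not exceed its mean over $I_{2n}$. Put $\Lambda_n=[\xi_n,\xi_{n+1})$. Then
$$[x_{2n+1},x_{2n+2}]\subset\Lambda_n\subset I_{2n+1}^*.$$
So $1\le D(\Lambda_n)\le C$, and the matrices $g_{\Lambda_n}^{-1}g_{\Lambda_{n+1}}$ are bounded.

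By the choice of the points, $F_2(\xi_n)$ and $F_2(\xi_{n+1})$ differ from the mean of $F_2$ over $I_{2n+1}^*$ by $O(a_{2n+1}/|\Lambda_n|)$. The rescaled data of $S$ and $\tilde S$ on $\Lambda_n$ therefore differ by $O(a_{2n+1})$. Comparing with the mean of $F_1$ over $I_{2n+2}$ also gives
$$|\Lambda_n|\,\big|(F_1)_{\Lambda_{n+1}}-(F_1)_{\Lambda_n}\big|\le C(a_{2n+1}+a_{2n+3}).$$

Define
$$M_n=g_{\Lambda_n}^{-1}T_{\Lambda_n}g_{\Lambda_{n+1}}=\hat T_{\Lambda_n}\,g_{\Lambda_n}^{-1}g_{\Lambda_{n+1}},$$
and define $\tilde M_n$ in the same way from $\tilde S$, using the same intervals. For large $n$ we have $1/2\le\tilde D(\Lambda_n)\le C$. By Lemma 5.1 and formula (5.2) for the cells $\Lambda_n$, both sequences are chains from some index on. The Lipschitz property gives, on every disc $U$,
$$\|\tilde M_n-M_n\|_U\le C(a_{2n+1}+a_{2n+3}).$$
By Theorem 3.2 and Lemmas 2.2 and 2.3, the two chains have the same sets $\mathrm{Sz}$ and $\sigma_{\rm ess}$.

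The Weyl function $m$ of each string has the form $T(m_*)$, where $m_*$ is the Weyl function of its chain and $T$ is real, entire and unimodular. This relation preserves real meromorphic continuation, and hence $\sigma_{\rm ess}$. It also preserves $\mathrm{Sz}$. Indeed, on $\mathbb R$ we have $\operatorname{Im}m\ge\|T\|^{-2}|m_*+i|^{-2}\operatorname{Im}m_*$, and the same holds with $m$ and $m_*$ exchanged. This proves the main assertion.

### 5.4 Condition (1.4) implies (1.3)

Let $B_x=\{t:|t-x|<\gamma(x)/2\}$. If $t\in B_x$, then $\gamma(x)\le2\gamma(t)$. So $|\{x:t\in B_x\}|\le2\gamma(t)$, and for any $F$ and $c$,
$$\iint_{t\in B_x}|F(t)-F(x)|^2dt\,dx\le6\int\gamma\,|F-c|^2dx. \tag{5.3}$$
This handles $F_1$.

Let $h$ be the Hellinger measure in (1.4). We have $\gamma(x)\upsilon(B_x)\le1$ and $\gamma(x)h(B_x)\le2\int\gamma\,dh$. By the Cauchy–Schwarz inequality,
$$|\tilde\upsilon-\upsilon|(B_x)\le h(B_x)+2\sqrt{h(B_x)\upsilon(B_x)}\le C\sqrt{h(B_x)/\gamma(x)}.$$
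The integral (1.3) for $F_2$ is thus at most $C\int h(B_x)\,dx\le C\int\gamma\,dh$. Theorem 1 is proved. ∎

## 6. The Camassa–Holm problem

*Proof of Theorem 2.* By [EK21, §7], the substitution $t=e^x-1$, $f=e^{x/2}g$ turns (1.2) into a string of infinite length. The Weyl function changes only by $1/(2z)$. Both $\omega$ and $\upsilon$ are transformed by the same rule, $\chi_s(h)=\chi\big(e^{-x}h(e^x-1)\big)$. For $\chi(h)=\int(vh+v'h')$ this rule produces the normalized antiderivative
$$F(t)=v(0)-\frac{(v+v')(\log(1+t))}{1+t}.$$
Hence $\int t\,|F-v(0)|^2dt\le\|v+v'\|_{L^2}^2$.

Apply this with $v=\tilde u-u$, and with the Riesz representative $v\in H^1$ of $\tilde\upsilon-\upsilon$. Since $\gamma(t)\le t$, inequality (5.3) gives (1.3), whichever problem is taken as the background. If one of the problems has absolutely continuous spectrum, Theorem 1 applies. Otherwise both Szegő sets are empty. ∎

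*Proof of Theorem 3.* The vector $\eta=(g'/z-u'g,\ g)^T$ satisfies
$$\eta_2'=z(\eta_1+u'\eta_2),\qquad d\eta_1=\Big(\frac1{4z}-u\Big)\eta_2\,dx-zu'(\eta_1+u'\eta_2)\,dx-z\eta_2\,d\upsilon. \tag{6.1}$$
This system is traceless, and
$$-d[\eta]=\operatorname{Im}z\,\Big(|z|^{-2}\big(|g'|^2+\tfrac14|g|^2\big)dx+|g|^2d\upsilon\Big).$$
Let $z$ lie in a compact subset of $\mathbb C\setminus\{0\}$, and let $I=[np,(n+1)p]$. By Gronwall's inequality, $M_n$ is bounded and the values of $|\eta|$ on $I$ are mutually comparable. Also $\int_I|\eta|\le C\|g\|_{H^1(I)}$. This proves (2.1).

So $(M_n)$ is a chain on $\mathbb C\setminus\{0\}$, and $m_n$ is the Weyl function of (1.2) on $[np,\infty)$. Apply Theorem 4.1. ∎

**The whole line.** Let $(u,\upsilon)$ be uniform on $\mathbb R$. Give $H^1(\mathbb R)$ the squared norm $\int(|g'|^2+\frac14|g|^2)$. The form
$$\omega(|g_1|^2)+2\operatorname{Re}\int g_1\bar g_2\,d\upsilon$$
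defines a bounded self-adjoint operator $\mathcal K$ on $H^1(\mathbb R)\oplus L^2(\upsilon)$. The realization of (1.2) is the relation $\mathcal K^{-1}$, so $0$ is not in the spectrum.

The compression of $\mathcal K$ to the hyperplane $g_1(0)=0$ is the direct sum of the corresponding operators for the two half-lines. By Weyl's theorem, the essential spectrum is the union of the two half-line essential spectra. By the Kato–Rosenblum theorem, the absolutely continuous part is the direct sum of the two half-line parts.

In particular, perturb both half-lines as in Theorem 2. The absolutely continuous spectrum then has multiplicity two on the intersection of the two background Szegő sets. The background $u=1$, $\upsilon=0$ has $\mathrm{Sz}=(1/4,\infty)$, which recovers [EK21, Theorem 1.1].

## 7. Slowly varying coefficients

*Proof of Theorem 4.* Let $d_n$ be the restriction of $(u,\upsilon)$ to $[np,(n+1)p)$, translated to $[0,p)$. We use the $H^1$ norm for the first component and total variation for the second. Let $\mathsf S$ be the shift of sequences and $\Delta=\mathsf S-1$. Then $d$ is bounded and $\Delta^kd\in\ell^2$.

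The iteration series for (6.1) shows that $M_n(z)=\Phi(d_n,z)$ with $\Phi$ analytic. All derivatives of $\Phi$ are bounded for bounded data, locally uniformly in $z\ne0$.

*Step 1: interpolation.* Put
$$b_n=\sup_{R\ge1}\frac1R\sum_{j\ge0,\ |j-n|<R}\|\Delta^kd_j\|,\qquad\delta_n=b_n^{1/k}.$$
Then $b\in\ell^2$ by the Hardy–Littlewood maximal theorem, and $b_{n\pm1}\le2b_n$. We claim the pointwise Gagliardo–Nirenberg inequality
$$\|\Delta^jd_n\|\le C\delta_n^j\qquad(0\le j\le k). \tag{7.1}$$
Only $0<j<k$ needs proof. For an integer $R\ge1$ let $\mathsf A=R^{-1}\sum_{0\le i<R}\mathsf S^i$. Then $\mathsf A\Delta=(\mathsf S^R-1)/R$. Also $\mathsf A-1=\mathsf B\Delta$, where $\mathsf B$ is a polynomial in $\mathsf S$ of degree less than $R$ with coefficients in $[0,1]$.

Choose polynomials with $t^jP(t)+(t-1)^{k-j}Q(t)=1$. Then
$$\Delta^j=P(\mathsf A)(\mathsf A\Delta)^j+Q(\mathsf A)\mathsf B^{k-j}\Delta^k .$$
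The polynomial $Q(\mathsf A)\mathsf B^{k-j}$ has degree $O(R)$ and coefficients $O(R^{k-j-1})$. So $\|\Delta^jd_n\|\le C(R^{-j}+R^{k-j}b_n)$. Take $R=\lceil1/\delta_n\rceil$, or let $R\to\infty$ if $b_n=0$. This proves (7.1).

*Step 2: a symbol calculus.* Consider sequences $a_n(z)$, defined for large $n$ and holomorphic on a common disc $U$ about $\lambda_0$. Write $a\in\mathcal S^j$ if
$$\|\Delta^ia_n\|_U\le C_i\,\delta_n^{\min(i+j,k)}\qquad\text{for all }i\ge0.$$
Then $\Delta\mathcal S^j\subset\mathcal S^{j+1}$ and $\mathcal S^k\subset\ell^2$. By the Leibniz rule, $\mathcal S^j\mathcal S^{j'}\subset\mathcal S^{j+j'}$.

Suppose $a\in\mathcal S^0$ and $F$ is holomorphic with bounded derivatives in a uniform neighbourhood of the values of $a$. Then $F(a)\in\mathcal S^0$. To see this, let $i\le k$ and $P(s)=\sum_{l\le i}\binom sl\Delta^la_n$. On $[0,i]$ we have $P^{(l)}=O(\delta_n^l)$, so $(F\circ P)^{(i)}=O(\delta_n^i)$. The difference $\Delta^iF(a)_n$ is an average of this derivative. The same argument, with (7.1), shows that $M\in\mathcal S^0$.

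Finally, let $a,a'\in\mathcal S^0$ and $a-a'\in\mathcal S^j$ with $j\ge1$. Integrating the derivative of $F$ along the segment from $a'$ to $a$ gives $F(a)-F(a')\in\mathcal S^j$.

*Step 3: repeated conjugation.* This follows Stolz's repeated diagonalization [St]. Let $\tau(\lambda_0)<2$.

For $A\in SL_2(\mathbb R)$ with $|\operatorname{tr}A|<2$, let $\mathcal C(A)$ be the upper triangular element of $SL_2(\mathbb R)$, with positive diagonal, that maps $i$ to the fixed point of $A$ in $\mathbb C_+$. Then $\mathcal C(A)^{-1}A\,\mathcal C(A)$ is a rotation, and $\mathcal C(A)=I$ if $A$ is a rotation. The map $\mathcal C$ extends holomorphically to a complex neighbourhood of any compact set of such matrices.

Start from $M^{(0)}=M$ and put
$$C_n^{(j)}=\mathcal C(M_n^{(j)}),\qquad R_n^{(j)}=(C_n^{(j)})^{-1}M_n^{(j)}C_n^{(j)},\qquad M_n^{(j+1)}=(C_n^{(j)})^{-1}M_n^{(j)}C_{n+1}^{(j)}.$$
We show by induction that these sequences are defined for large $n$ on a small disc, that they lie in $\mathcal S^0$, and that $C^{(j)}-I\in\mathcal S^j$. For $j=0$ this follows from Step 2. If it holds for $j$, then
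$$M^{(j+1)}-R^{(j)}=R^{(j)}(C^{(j)})^{-1}\Delta C^{(j)}\in\mathcal S^{j+1}.$$
In particular, the traces change by $o(1)$. So $C^{(j+1)}$ is defined after shrinking the disc. Since $\mathcal C(R^{(j)})=I$, Step 2 gives $C^{(j+1)}-I\in\mathcal S^{j+1}$. The relations $R_n^{(j)}\in SO_2(\mathbb C)$ and $\mathcal C(R_n^{(j)})=I$ extend from real $z$ by analyticity.

Thus $M^{(k)}-R^{(k-1)}\in\ell^2$. This is (1.5) with $G_n=C_n^{(0)}\cdots C_n^{(k-1)}$, so $\lambda_0\in\mathrm{Sz}$.

*Step 4: the upper bound,* as in [LS]. Let $\tau(\lambda_0)>2$. By Montel's theorem there is a subsequence $M_{n_j}\to M_\infty$ with $|\operatorname{tr}M_\infty|>2$ on an interval $J$ about $\lambda_0$. By (7.1), $M_{n+1}-M_n\to0$. Hence $M_{n_j,n_j+l}\to M_\infty^l$ for each $l$.

Now (2.3) gives $\sup_l\int_J\|M_\infty^l\|\rho<\infty$. Since $\|M_\infty^l\|\to\infty$ on $J$, we get $\rho=0$ almost everywhere on $J$. ∎

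*Proof of Corollary 5.* (a) Theorem 4 applies with $k=1$, and $M_n\to M_{\rm per}$. The analytic function $\operatorname{tr}M_{\rm per}(z)$ tends to $2\cosh(p/2)>2$ as $z\to0$. So it equals $\pm2$ only on a countable set.

(b) Let $f$ be $u_0$ or $v_0$. Then $\Delta_p^kf$ is the convolution of $f^{(k)}$ with a compactly supported spline of bounded variation, so it lies in $H^1$. Also $\|f'\|_{L^2(x,x+p)}\to0$. This is clear for $k=1$. For $k\ge2$ it follows from Landau's inequality
$$|f'(x)|\le C\Big(R^{-1}\|f\|_\infty+R^{k-2}\int_x^{x+R}|f^{(k)}|\Big),\qquad R>0.$$
So Theorem 4 applies for every $p$. Comparison with constant coefficients gives
$$\operatorname{tr}M_n(\lambda)=2\cos\big(p\sqrt{q_\lambda(np)}\big)+o(1),\qquad q_\lambda=\lambda u_0+\lambda^2v_0-\tfrac14 .$$
If $\liminf q_\lambda>0$, then $\tau(\lambda)<2$ for small $p$. If $\liminf q_\lambda<0$, then $\tau(\lambda)>2$ for every $p$.

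For $s>1$ we have $q_{s\lambda}\ge sq_\lambda+(s-1)/4$. So $\liminf q_\lambda=0$ for at most one $\lambda$ of each sign. The last assertion follows from Lemma 2.3 and the fact that $0\notin\sigma_{\rm ess}$. ∎

## 8. The exponent 2 is sharp

This section adapts the sparse and random constructions of [P, KLS98].

**Proposition 8.1.** *There is a smooth $u$ such that $u-1$ and all its derivatives lie in $L^q$ for every $q>2$, while (1.2) with $\upsilon=0$ has no absolutely continuous spectrum.*

*Proof.* Fix a real $b\in C_c^\infty(0,1)$, $b\ne0$, and let
$$u=1+\sum_{j\ge1}j^{-1/2}b(x-t_j).$$
Here $t_0=0$, and the increments $t_j-t_{j-1}$ are independent and uniformly distributed on $[1,1+j^2]$. By Lemma 2.3, $\sigma_{\rm ess}=[1/4,\infty)$.

Let $\lambda=1/4+\kappa^2$, where $\kappa>0$ and $\hat b(2\kappa):=\int b\,e^{2i\kappa x}dx\ne0$. This excludes only countably many $\lambda>1/4$. Put $v=(g,g'/\kappa)^T$ with $v(0)=(1,0)^T$.

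Between the bumps, $v$ rotates with speed $\kappa$. The $j$-th bump acts by a matrix $B_j\in SL_2(\mathbb R)$ that does not depend on the positions. Variation of constants gives
$$\|B_j\|=1+j^{-1/2}\frac{\lambda(1+4\kappa^2)}{2\kappa}|\hat b(2\kappa)|+O(1/j).$$
The average of $|B_je|^{-2}$ over real unit vectors $e$ equals $1$. Hence, for large $j$,
$$\operatorname{avg}|B_je|^{-1}=1-\tfrac12\operatorname{avg}\big(|B_je|^{-1}-1\big)^2\le1-c/j .$$
Given $t_1,\dots,t_{j-1}$, the length of $v(t_j)$ is fixed. Its direction has density at most $1+C/j^2$ with respect to the uniform distribution. So
$$\mathbb E|v(t_{j+1})|^{-1}\le(1+C/j^2)(1-c/j)\,\mathbb E|v(t_j)|^{-1},$$
and $\mathbb E|v(t_j)|^{-1}\to0$.

Apply Fubini's theorem and dominated convergence to $\min(1,|v(t_j)|^{-1})/(1+\lambda^2)$. We obtain a realization and a subsequence along which $|v(t_j)|\to\infty$ for almost every $\lambda>1/4$. With $p=1$, the norms $\|M_{0,\lfloor t_j\rfloor}(\lambda)\|$ then tend to infinity as well. By (2.3) and Fatou's lemma, $\rho=0$ almost everywhere. ∎
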